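\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[The Neumann problem outside a convex obstacle]{The nonlinear Schr\"odinger equation outside a convex obstacle with Neumann, Robin and mixed boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
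\keywords{Initial-boundary value problem, Neumann condition, convex obstacle, Strichartz estimates, boundary Bourgain space, well-posedness}
\subjclass[2020]{35Q55, 35B45, 35G16, 35L05}

\begin{abstract}
We treat the linear and the nonlinear Schr\"odinger equation outside a smooth strictly convex obstacle in $\R^n$, $n\ge2$, with a nonhomogeneous Neumann, Robin or mixed boundary condition. First, we prove all non-endpoint Strichartz estimates on bounded time intervals, with no loss of derivatives. These were known for the Dirichlet condition. We obtain them for every boundary condition given by a closed semibounded form. Second, we find the natural space for the boundary data, a curved version of the boundary Bourgain space of the half-space problem, and prove well-posedness in $L^2$ up to and including the mass-critical power. The proof removes the boundary values by a singular integral operator acting along the normal half-lines. By convexity, its commutator with the Laplacian is nonnegative up to lower order terms. The same operator gives sharp Strichartz estimates for the wave equation.
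\end{abstract}

\maketitle

\section{Introduction and Results}

Let $K\subset\R^n$, $n\ge2$, be a compact convex body with smooth boundary $\Gamma$. Let $\Omega=\R^n\setminus K$, and let $\nu$ be the unit normal pointing into $\Omega$. We call $K$ \emph{strictly convex} if the second fundamental form of $\Gamma$ is positive definite. This paper concerns the initial-boundary value problem (ibvp)
\begin{subequations}\label{nls}
\begin{alignat}{2}
&iu_t+\Delta u\pm|u|^\sigma u=0,\qquad&&(x,t)\in\Omega\times(0,T),\\
&u(x,0)=u_0(x),&&x\in\Omega,\\
&\partial_\nu u=Bu+g,&&(x,t)\in\Gamma\times(0,T),\label{bc}
\end{alignat}
\end{subequations}
whose basic case is the Neumann problem $B=0$. We show that the linear part of \eqref{nls} obeys the Strichartz estimates of the whole space, and we use them to solve \eqref{nls} in $L^2$. We begin with the boundary conditions and the data spaces.

The operator $B$ is specified through its form. Fix $\alpha_0\ge0$. A \emph{boundary form} is a closed Hermitian form $\fb$ on $L^2(\Gamma)$, whose domain $\mathcal D_\fb$ need not be dense, such that $\fb(f,f)\ge-\alpha_0\|f\|^2$. With $\gamma$ denoting the trace on $\Gamma$, set
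\begin{equation}\label{form}
\fh_\fb(u,v)=\int_\Omega\nabla u\cdot\nabla\bar v\,dx+\fb(\gamma u,\gamma v),
\qquad
\cV_\fb=\{u\in H^1(\Omega):\gamma u\in\mathcal D_\fb\}.
\end{equation}
By the trace inequality this form is closed and semibounded. It defines a self-adjoint realization $H_\fb$ of $-\Delta$, and we write $U_\fb(t)=e^{-itH_\fb}$. The main examples are the following.

\smallskip\noindent$\bullet$ $\fb=0$ gives the Neumann condition. $\mathcal D_\fb=\{0\}$ gives the Dirichlet condition, which we indicate by the subscript $D$.

\noindent$\bullet$ $\fb(f,f)=\int_\Gamma\alpha|f|^2$, with $\alpha:\Gamma\to[-\alpha_0,\infty]$ measurable, gives the Robin condition. If $\alpha$ takes only the values $\infty$ and $0$, this is the Dirichlet condition on an arbitrary measurable set and the Neumann condition on its complement.

\noindent$\bullet$ $\fb(f,f)=\int_\Gamma|\nabla_\Gamma f|^2$ gives the Ventcel condition $\partial_\nu u=-\Delta_\Gamma u$.

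\smallskip
Next, let $\{e_j\}$ be an orthonormal basis of $L^2(\Gamma)$ with $-\Delta_\Gamma e_j=\mu_j^2e_j$, $\mu_j\ge0$. For $g$ on $\Gamma\times\R$ put $\widehat g_j(\tau)=\int e^{-it\tau}\langle g(t),e_j\rangle dt$, and let
\begin{equation}\label{kappa}
\kappa=\kappa_j(\tau)=\big(1+|\tau+\mu_j^2|+\mu_j^{4/3}\big)^{1/2}.
\end{equation}
The \emph{boundary Bourgain space} $\cB$ and its dual $\cB'$ have the norms
\begin{equation}
\|g\|_{\cB}^2=\sum_j\int_\R\kappa\,|\widehat g_j|^2d\tau,
\qquad
\|g\|_{\cB'}^2=\sum_j\int_\R\kappa^{-1}|\widehat g_j|^2d\tau .
\end{equation}
Without the term $\mu_j^{4/3}$, which comes from the curvature, $\cB$ is the exact analogue of the half-space norm $\cB^0$ of Himonas and Yan \cite{HY}. Note that
\begin{equation}\label{B-split}
\|g\|_\cB\simeq\|e^{-it\Delta_\Gamma}g\|_{H^{1/4}(\R;L^2(\Gamma))}+\|g\|_{L^2(\R;H^{1/3}(\Gamma))}.
\end{equation}
Hence $\cB'$ contains $L^2(\R;H^{-1/3}(\Gamma))$ and, by Sobolev embedding in time, $L^{4/3}(\R;L^2(\Gamma))$.

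Finally, a pair $(q,p)$ is \emph{admissible} if
\begin{equation}\label{adm}
\frac2q+\frac np=\frac n2,\qquad 2<q\le\infty,
\end{equation}
and $L^q_TL^p$ stands for $L^q(0,T;L^p(\Omega))$. Throughout, constants may depend on $K$, on $\alpha_0$ and on the exponents, but not otherwise on $\fb$.

\begin{theorem}[Well-posedness]\label{wp}
Let $K$ be strictly convex and let $\fb$ be a boundary form. Let $0<\sigma\le4/n$, $p=\sigma+2$ and $q=4p/(n\sigma)$. For any $u_0\in L^2(\Omega)$ and $g\in\cB'$ there is $T\in(0,1]$ such that \eqref{nls} has a unique solution $u\in C([0,T];L^2(\Omega))\cap L^q_TL^p$, and $u$ depends on $(u_0,g)$ in a locally Lipschitz way. If $\sigma<4/n$, one can take
\begin{equation}\label{life}
T=c_0\big(1+\|u_0\|_{L^2}+\|g\|_{\cB'}\big)^{-4\sigma/(4-n\sigma)},
\end{equation}
and the solution is global when $g=0$. If $\sigma=4/n$, one can take $T=1$ for small data.
\end{theorem}

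The theorem rests on the estimate
\begin{equation}\label{str}
\|U_\fb(t)u_0\|_{L^q_1L^p}\lesssim\|u_0\|_{L^2(\Omega)},\qquad(q,p)\text{ admissible}.
\end{equation}
For the Dirichlet condition outside a strictly convex obstacle, \eqref{str} was proved by Ivanovici \cite[Theorem 1.7]{Iv}, even globally in time. Her proof uses the Melrose--Taylor parametrix, as did that of Smith and Sogge \cite{SS} for the Dirichlet wave equation.

For the Neumann condition, \eqref{str} has to our knowledge remained open. Outside non-trapping obstacles, Burq, G\'erard and Tzvetkov \cite{BGT} proved it with a loss of $1/q$ derivatives. The loss was reduced to $1/(2q)$ by Anton \cite{An} and to $1/(3q)$ by Blair, Smith and Sogge \cite{BSS}. The latter authors also obtained scale invariant estimates in part of the subcritical region $2/q+n/p<n/2$. The Neumann problem outside strictly convex obstacles was taken up by Blair \cite{Bl14,Bl17}, who proved scale invariant estimates for subcritical exponents. These require data of positive regularity and do not reach the line \eqref{adm}. The recent work \cite{IS} on the Neumann problem concerns waves inside a convex domain.

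Nonzero boundary data on curved domains were studied by Audiard \cite{Au15} for the Dirichlet problem. Spaces with the weight $|\tau+\xi'^2|$ have been used on the half-space in \cite{Au19,HM,HY}. For the wave equation, sharp trace estimates that reflect the curvature of the boundary are due to Tataru \cite{Ta}.

Our treatment of the boundary data adapts the way \cite{HY} handles the half-space. There the tangential variables are treated as parameters, and the Fokas formula splits the contribution of the boundary into two parts. One is an oscillatory integral. The other is a superposition of boundary layers $e^{-\kappa x_n}$ with $\kappa^2=|\tau+\xi'^2|$. Estimating them reveals the boundary space. It also places the solution in the Bourgain space $X^{0,b}$, $b<1/2$, of a reference flow that does not see the boundary condition.

No solution formula is available on $\Omega$, and we proceed in three steps. First, we build an operator on the normal half-lines that removes the boundary values. It lets us compare $U_\fb$ with the reference flow $U_D$. Second, we test the solution against boundary layers of width $1/\kappa$, which produces the space $\cB$. Third, we solve \eqref{nls} by contraction.

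\medskip\noindent{\bf Solving the Linear Problem.}
Consider the forced linear ibvp $iu_t+\Delta u=F$, $u(0)=u_0$, with the boundary condition \eqref{bc}. Its weak form is $iu_t=H_\fb u+F+\gamma^*g$, where $\gamma^*g$ is the functional $v\mapsto\langle g,\gamma v\rangle$ on $\cV_\fb$. Its solution is
\begin{equation}\label{sol}
S[u_0,g;F](t)=U_\fb(t)u_0-i\int_0^tU_\fb(t-t')\big(F+\gamma^*g\big)(t')\,dt'.
\end{equation}
This makes sense in $\cV_\fb^*$ when $F$ and $g$ are square integrable, and the next theorem extends it by density. By a solution of \eqref{nls} we mean a solution of $u=S[u_0,g;\mp|u|^\sigma u]$.

\medskip\noindent{\bf Linear Estimates.}
The following is our main result. Its case $\fb=0$, $g=0$, $F=0$ is \eqref{str} for the Neumann problem.

\begin{theorem}[Linear estimates]\label{lin}
Let $K$ be strictly convex, let $\fb$ be a boundary form, and let $(q,p)$ and $(\tilde q,\tilde p)$ be admissible. Then $S[u_0,g;F]\in C([0,1];L^2(\Omega))$ and
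\begin{equation}\label{lin-est}
\|S[u_0,g;F]\|_{L^q_1L^p}\lesssim\|u_0\|_{L^2(\Omega)}+\|g\|_{\cB'}+\|F\|_{L^{\tilde q'}_1L^{\tilde p'}}.
\end{equation}
\end{theorem}

The weight $\kappa$ is the right one at every frequency, as the next result shows.

\begin{theorem}[Optimality]\label{opt}
Let $K$ be strictly convex and $\fb=0$, and fix a nonzero $\phi\in C_c^\infty(0,1)$. For any $j$ and any $\tau_0\in\R$, let $\kappa=\kappa_j(\tau_0)$ and $g=e^{it\tau_0}\phi(\kappa^2t)e_j$. Then, uniformly in $j$ and $\tau_0$,
\[
\|S[0,g;0]\|_{L^\infty_1L^2}\simeq\|g\|_{\cB'}\simeq\kappa^{-3/2}.
\]
\end{theorem}

Taking $\tau_0=-\mu_j^2$ shows, for instance, that $\cB'$ cannot be replaced by $L^2(\R;H^{-s}(\Gamma))$ for any $s>1/3$.

\medskip\noindent{\bf Changing the Boundary Condition.}
We do not construct a parametrix. Instead we prove that the Dirichlet estimate implies all the others. This part needs no curvature assumption.

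\begin{theorem}[Transference]\label{trans}
Let $K$ be convex and let $(q,p)$ be admissible. If \eqref{str} holds for the Dirichlet condition, then it holds for every boundary form $\fb$.
\end{theorem}

The method applies to waves as well. Choose $C_0$ so that $H_\fb+C_0\ge1$ for all $\fb$, and let $\mathcal H^s_\fb$ be the Sobolev scale with norm $\|(H_\fb+C_0)^{s/2}f\|_{L^2}$.

\begin{theorem}[Wave equation]\label{wave}
Let $K$ be strictly convex and let $\fb$ be a boundary form. Suppose that
\[
0<\frac12-\frac1p<\frac1n,\qquad
\frac1q=\frac{n-1}2\Big(\frac12-\frac1p\Big),\qquad
s=\frac{n+1}2\Big(\frac12-\frac1p\Big).
\]
Then solutions of $u_{tt}+H_\fb u=0$ satisfy
\begin{equation}\label{wave-est}
\|u\|_{L^q_1L^p}\lesssim\|u(0)\|_{\mathcal H^s_\fb}+\|u_t(0)\|_{\mathcal H^{s-1}_\fb}.
\end{equation}
\end{theorem}

This includes the original Strichartz estimate, for which $p=q=2(n+1)/(n-1)$ and $s=1/2$. We do not treat the Schr\"odinger endpoint $q=2$, unbounded time intervals, or waves with $p\ge2n/(n-2)$.

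Several of our tools come from elsewhere. The use of $\tanh(A/R)$, with $A$ the generator of dilations, as a bounded monotone observable is due to Soffer \cite{So}, who also computed its commutator with dilation analytic potentials; see also Kato \cite{Ka91}. Complex scaling of the distance to a convex obstacle is familiar from the theory of resonances \cite{SZ}. Positive commutators give smoothing estimates by the Kato--Putnam argument \cite{Ka68}, and smoothing estimates were used to transfer Strichartz estimates in \cite{RS}. The new observation is that adding a suitable imaginary constant to the observable makes it map every boundary condition to the Dirichlet one. This leaves its commutator unchanged and makes it bounded below on $L^p$.

\medskip\noindent{\bf Structure.}
In Section 2 we construct the operator on the normal half-lines, and in Section 3 we transplant it to $\Omega$. Section 4 proves Theorem \ref{trans}. In Section 5 we estimate boundary traces in $\cB$, and in Section 6 we prove Theorem \ref{lin}. Section 7 contains the proof of optimality and Section 8 that of well-posedness. Section 9 treats the wave equation.

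\section{The reduced problem on the normal half-lines}

Since $K$ is convex, each $x\in\Omega$ has a unique representation $x=y+r\nu(y)$ with $y\in\Gamma$ and $r>0$. The shape operator $Q=d\nu$ is symmetric and nonnegative. Put $J=\det(1+rQ)$ and $G(r)=(1+rQ)^{-2}$. Then
\begin{equation}\label{coord}
dx=J\,dr\,dy,\qquad|\nabla u|^2=|u_r|^2+G\nabla_\Gamma u\cdot\nabla_\Gamma\bar u .
\end{equation}
We work on $M=\R_+\times\Gamma$ with the measure $dr\,dy$, and we write $w(0)$ for the trace of $w$ at $r=0$. Inner products are linear in the first slot. On the Sobolev space $H^1(M)$ of the product metric we define
\begin{equation}
\fa(w,w')=\langle w_r,w'_r\rangle+\langle G\nabla_\Gamma w,\nabla_\Gamma w'\rangle .
\end{equation}

The dilations $D_sw(r)=e^{s/2}w(e^sr)$ form a unitary group $e^{isA}$ on $L^2(M)$, with $A=-i(r\partial_r+\frac12)$. We fix
\[
\vartheta=\frac\pi3,\qquad\beta=\tan\frac\vartheta2,\qquad\Theta=\tanh(\vartheta A),\qquad w^\flat=\sech(\vartheta A)w .
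\]
The operator $\Theta$ is bounded and self-adjoint. From the formula
\[
\int_\R\frac{\sin\lambda s}{\sinh(3s/2)}\,ds=\frac{2\pi}3\tanh\vartheta\lambda
\]
and the substitution $r'=e^sr$, we obtain its kernel:
\begin{equation}\label{kernel}
\Theta w(r)=\frac3{\pi i}\,\mathrm{p.v.}\int_0^\infty\frac{rr'}{r'^3-r^3}\,w(r')\,dr'.
\end{equation}

\begin{remark}\rm
Let $\omega=e^{2\pi i/3}$, and let $\widehat w$ be the half-line Fourier transform of $w$. Partial fractions turn \eqref{kernel} into
\[
\Theta w=\frac1{2\pi}\int_\R e^{i\xi r}\operatorname{sgn}\xi\;\widehat w(\xi)\,d\xi
+\frac1\pi\int_0^\infty\big[\bar\omega e^{i\omega\xi r}\widehat w(\xi)-\omega e^{-i\bar\omega\xi r}\widehat w(-\xi)\big]d\xi .
\]
As in the Fokas formula of \cite{HY}, the first integral is oscillatory, while the second runs along complex rays and consists of boundary layers.
\end{remark}

The commutator of $\fa$ with $\Theta$ is the Hermitian form
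\begin{equation}
\fc(w,w')=i\big[\fa(\Theta w,w')-\fa(w,\Theta w')\big],\qquad\fc(w)=\fc(w,w)=2\im\fa(w,\Theta w).
\end{equation}

\begin{theorem}\label{half}
{\rm(i)} The maps $w\mapsto\Theta w$ and $w\mapsto w^\flat$ are bounded on $H^1(\R_+;L^2(\Gamma))$ and on $H^1(M)$, and
\begin{equation}\label{traces}
(\Theta w)(0)=-i\beta\,w(0),\qquad w^\flat(0)=w(0)/\cos(\vartheta/2).
\end{equation}
{\rm(ii)} For every $w\in H^1(M)$,
\begin{equation}\label{pos}
\fc(w)=\sin(2\vartheta)\,\|\partial_rw^\flat\|^2+\big\langle d(rQ)\nabla_\Gamma w^\flat,\nabla_\Gamma w^\flat\big\rangle\ge0,
\end{equation}
where $d(\rho)=-\im(1+e^{i\vartheta}\rho)^{-2}\simeq\rho(1+\rho)^{-3}$ for $\rho\ge0$.

\noindent{\rm(iii)} For $2\le p<\infty$ and scalar $w\in H^1(\R_+)$,
\begin{equation}\label{Lp}
\|w\|_{L^p(\R_+)}\le C_p\|(\Theta+i\beta)w\|_{L^p(\R_+)}.
\end{equation}
\end{theorem}

The proof uses the following lemma.

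\begin{lemma}\label{mellin}
Let $m$ be bounded and holomorphic in the strip $|\im\lambda|<5/4$. For $w\in H^1(\R_+;L^2(\Gamma))$,
\begin{equation}\label{mel}
\partial_r\,m(A)w=m(A-i)w_r,\qquad(m(A)w)(0)=m(-i/2)\,w(0).
\end{equation}
Also, $m(A)$ commutes with $\nabla_\Gamma$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{mellin}.}
Let $m_\epsilon(\lambda)=m(\lambda)e^{-\epsilon\lambda^2}$. By a contour shift, $m_\epsilon(\lambda)=\int k_\epsilon(s)e^{is\lambda}ds$ with $|k_\epsilon(s)|\le C_\epsilon e^{-9|s|/8}$. Thus $m_\epsilon(A)=\int k_\epsilon(s)D_s\,ds$. The assertions for $m_\epsilon$ now follow from
\[
\partial_rD_s=e^sD_s\partial_r,\qquad(D_sw)(0)=e^{s/2}w(0),\qquad\nabla_\Gamma D_s=D_s\nabla_\Gamma .
\]
As $\epsilon\to0$, the operators $m_\epsilon(A)$ and $m_\epsilon(A-i)$ converge strongly on $L^2$. Hence $m_\epsilon(A)w\to m(A)w$ in $H^1(\R_+;L^2(\Gamma))$, and the traces converge as well. \hfill$\square$

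\medskip\noindent{\bf Proof of Theorem \ref{half}.}
The poles of $\tanh\vartheta\lambda$ and $\sech\vartheta\lambda$ closest to the real axis are $\pm3i/2$. Hence (i) follows from Lemma \ref{mellin}. For the other parts we use, for real $\lambda$ and $0\le\delta\le1$,
\begin{equation}\label{imtanh}
-\im\tanh\vartheta(\lambda-i\delta)=\frac{\sin2\vartheta\delta}{\cosh2\vartheta\lambda+\cos2\vartheta\delta}=\frac{\sin2\vartheta\delta}{2|\cosh\vartheta(\lambda-i\delta)|^2}.
\end{equation}

\smallskip\noindent\underline{\it The normal part of \eqref{pos}.}
By \eqref{mel} and \eqref{imtanh} with $\delta=1$,
\[
2\im\langle w_r,\tanh(\vartheta(A-i))w_r\rangle=\sin(2\vartheta)\|\sech(\vartheta(A-i))w_r\|^2=\sin(2\vartheta)\|\partial_rw^\flat\|^2 .
\]

\noindent\underline{\it The tangential part of \eqref{pos}.}
Let $f=\nabla_\Gamma w$. Then $f^\flat$ lies in the domain of $e^{\pm\vartheta A}$, and we set $f_\pm=e^{\pm\vartheta A}f^\flat$. We have $f=\frac12(f_++f_-)$ and $\Theta f=\frac12(f_+-f_-)$. Since $G$ is symmetric,
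\[
2\im\langle Gf,\Theta f\rangle=-\im\langle Gf_+,f_-\rangle .
\]
Because $Q\ge0$, the matrix $G(z)$ is bounded and holomorphic in $\re z>0$. By the spectral theorem, the function
\[
s\longmapsto\big\langle G(e^sr)\,e^{isA}f_+,\,e^{i\bar sA}f_-\big\rangle
\]
is therefore continuous for $0\le\im s\le\vartheta$ and holomorphic inside this strip. It is constant for real $s$, so it is constant. Evaluating it at $s=0$ and at $s=i\vartheta$ gives
\[
\langle Gf_+,f_-\rangle=\langle G(e^{i\vartheta}r)f^\flat,f^\flat\rangle .
\]
This proves \eqref{pos}. The size of $d$ follows from $d(\rho)=2\rho\sin\vartheta\,(1+\rho\cos\vartheta)|1+e^{i\vartheta}\rho|^{-4}$.

\smallskip\noindent\underline{\it Estimate \eqref{Lp}.}
Let $\delta=\frac12-\frac1p<\frac12$. By \eqref{imtanh}, in the strip $-\delta\le\im\lambda\le0$ we have
\[
\im(\tanh\vartheta\lambda+i\beta)\ge\beta-\tan\vartheta\delta>0 .
\]
So $m(\lambda)=(\tanh\vartheta\lambda+i\beta)^{-1}$ is bounded and holomorphic there, and $m'$ decays exponentially. The map $h\mapsto e^{s/p}h(e^s)$ is an isometry of $L^p(\R_+)$ onto $L^p(\R)$. For $h\in C_c^\infty(\R_+)$, a contour shift shows that it turns $m(A)$ into the Fourier multiplier $m(\xi-i\delta)$. By Mikhlin's theorem and density, $\|m(A)h\|_{L^p}\le C_p\|h\|_{L^p}$ for $h\in L^2\cap L^p$. Now take $h=(\Theta+i\beta)w$, which lies in $H^1(\R_+)$. \hfill$\square$

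\section{Commutator estimates on the exterior domain}

Fix $2\le p<\infty$. Choose $R_0$ with $K\subset\{|x|<R_0-1\}$, and let $R_1=2R_0+3$. A number $R_2\ge2(R_1+1)$, depending on $p$, will be chosen below. For $j=1,2$ let $\chi_j(r)$ be a real smooth function equal to $1$ for $r\le R_j$ and to $0$ for $r\ge R_j+1$. Let $\zeta\in C_c^\infty(\{|x|>R_0\})$ be real and equal to $1$ where $R_1-1\le r\le R_2+2$.

Define $\Lambda_j:L^2(\Omega)\to L^2(M)$ by $\Lambda_ju=\chi_jJ^{1/2}u$, so that $\Lambda_j^*w=\chi_jJ^{-1/2}w$. Then set
\begin{equation}
\cP_j=\Lambda_j^*\Theta\Lambda_j,\qquad\cT_0=1-\chi_1,\qquad\cT_1=\Lambda_2^*(\Theta+i\beta)\Lambda_1 .
\end{equation}
These operators and their adjoints are bounded on $L^2(\Omega)$ and on $H^1(\Omega)$, and $\cP_j$ is self-adjoint. By \eqref{traces} we have $\gamma\cP_ju=-i\beta\gamma u$ and $\gamma\cT_ku=0$. Hence
\begin{equation}\label{map}
\cP_j:\cV_\fb\to\cV_\fb,\qquad\cT_k:\cV_\fb\to H^1_0(\Omega),\qquad\cT_k^*:H^1_0(\Omega)\to H^1_0(\Omega)\subset\cV_\fb .
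\end{equation}
For $u\in H^1(\Omega)$ we use the quantities
\begin{equation}
\|u\|_*=\|u\|_{L^2(\Omega)}+\|\zeta u\|_{H^{1/2}(\R^n)},\qquad
\fn(u)^2=\fc(\Lambda_1u)+\fc(\Lambda_2u)+\|u\|_*^2 .
\end{equation}

\begin{proposition}\label{comm}
If $R_2$ is large enough, then for $u\in\cV_\fb$, $v\in H^1_0(\Omega)$, $j=1,2$ and $k=0,1$,
\begin{gather}
\|u\|_{L^p(\Omega)}\lesssim\|\cT_0u\|_{L^p(\Omega)}+\|\cT_1u\|_{L^p(\Omega)},\label{recover}\\
\fc(\Lambda_ju)\le4\im\fh_\fb(u,\cP_ju)+C\|u\|_*^2,\label{mono}\\
\big|\fh_D(\cT_ku,v)-\fh_\fb(u,\cT_k^*v)\big|\lesssim\fn(u)\,\fn(v).\label{inter}
\end{gather}
\end{proposition}

We first record how the form $\fh_\fb$ looks on $M$.

\begin{lemma}\label{loc}
Let $u\in\cV_\fb$, and let $\varphi\in H^1(M)$ satisfy $\varphi(0)\in\mathcal D_\fb$. Then
\begin{equation}\label{loc-id}
\fh_\fb(u,\Lambda_j^*\varphi)=\fa(\Lambda_ju,\varphi)+\tilde\fb(\gamma u,\varphi(0))+\langle E_ju,\varphi\rangle .
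\end{equation}
Here $\tilde\fb(f,f)=\fb(f,f)+\frac12\int_\Gamma(\operatorname{tr}Q)|f|^2$, and
\[
E_ju=2\chi_j'\,\partial_r(J^{1/2}u)+(\chi_j''+\chi_jV)J^{1/2}u
\]
for a smooth function $V$. Moreover, for $u,v\in H^1(\Omega)$ and $j,l\in\{1,2\}$,
\begin{equation}\label{err}
|\langle E_ju,\Lambda_lv\rangle|+|\langle E_ju,\Theta\Lambda_lv\rangle|\lesssim\|u\|_*\|v\|_* .
\end{equation}
\end{lemma}

\noindent{\bf Proof of Lemma \ref{loc}.}
Let $\ell=\frac12\log J$ and $W=J^{1/2}u$, so that $J^{1/2}\partial u=\partial W-W\partial\ell$ for any first derivative $\partial$. We insert this in \eqref{coord} and integrate the cross terms by parts. Since $\ell_r(0)=\frac12\operatorname{tr}Q$, we get
\[
\fh_\fb(u,\Lambda_j^*\varphi)=\fa(W,\chi_j\varphi)+\langle VW,\chi_j\varphi\rangle+\tilde\fb(\gamma u,\varphi(0)),
\]
with $V=\ell_{rr}+\ell_r^2+\operatorname{div}_\Gamma(G\nabla_\Gamma\ell)+G\nabla_\Gamma\ell\cdot\nabla_\Gamma\ell$. Also,
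\[
\fa(W,\chi_j\varphi)-\fa(\chi_jW,\varphi)=\langle2\chi_j'W_r+\chi_j''W,\varphi\rangle .
\]
This gives \eqref{loc-id}.

In \eqref{err} only the term $\chi_j'W_r$ needs attention. Write $H^s_r=H^s(\R;L^2(\Gamma))$. Take $\phi,\tilde\phi\in C_c^\infty(R_1-1,R_2+2)$ with $\phi=1$ on $[R_1,R_2+1]$ and $\tilde\phi=1$ near the support of $\phi$. Then
\[
|\langle\chi_j'W_r,\varphi\rangle|\lesssim\|\phi W\|_{H^{1/2}_r}\|\phi\varphi\|_{H^{1/2}_r}.
\]
By interpolation between $L^2$ and $H^1$, we have $\|\phi W\|_{H^{1/2}_r}\lesssim\|u\|_*$ and $\|\tilde\phi\Lambda_lv\|_{H^{1/2}_r}\lesssim\|v\|_*$. This settles the case $\varphi=\Lambda_lv$.

For $\varphi=\Theta\Lambda_lv$, note that $\phi\Theta\tilde\phi$ is bounded on $H^{1/2}_r$, by Theorem \ref{half}(i) and interpolation. By \eqref{kernel}, the operator $\phi\Theta(1-\tilde\phi)$ has a smooth kernel, so it maps $L^2$ functions supported in $r\le R_2+1$ boundedly into $H^1_r$. Hence $\|\phi\Theta\Lambda_lv\|_{H^{1/2}_r}\lesssim\|v\|_*$. \hfill$\square$

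\medskip\noindent{\bf Proof of Proposition \ref{comm}.}

\smallskip\noindent\underline{\it Estimate \eqref{recover}.}
For almost every $y$, the function $w=\Lambda_1u(\cdot,y)$ lies in $H^1(\R_+)$ and vanishes for $r\ge R_1+1$. For $r\ge R_2$, formula \eqref{kernel} gives $|(\Theta+i\beta)w(r)|\le Cr^{-2}\|w\|_{L^p}$, with $C$ independent of $R_2$. Thus \eqref{Lp} implies
\[
\|w\|_{L^p}\le C_p\|\chi_2(\Theta+i\beta)w\|_{L^p}+C_p'R_2^{-1}\|w\|_{L^p}.
\]
We fix $R_2$ so that the last term can be absorbed, and integrate the $p$th power in $y$. Since $J\simeq1$ for $r\le R_2+1$, we obtain $\|\chi_1u\|_{L^p}\lesssim\|\cT_1u\|_{L^p}$. This gives \eqref{recover}.

\smallskip\noindent\underline{\it Estimate \eqref{mono}.}
Let $w=\Lambda_ju$, and apply \eqref{loc-id} with $\varphi=\Theta w$. By \eqref{traces} and \eqref{err},
\begin{align*}
2\im\fh_\fb(u,\cP_ju)&=\fc(w)+2\beta\,\tilde\fb(\gamma u,\gamma u)+2\im\langle E_ju,\Theta w\rangle\\
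&\ge\fc(w)-2\beta\alpha_0\|w(0)\|^2-C\|u\|_*^2 .
\end{align*}
By \eqref{traces} and \eqref{pos},
\[
\|w(0)\|^2\le\|w^\flat(0)\|^2\le2\|w^\flat\|\,\|\partial_rw^\flat\|\lesssim\|u\|_*\,\fc(w)^{1/2}.
\]
So the boundary term is at most $\frac12\fc(w)+C\|u\|_*^2$, and \eqref{mono} follows.

\smallskip\noindent\underline{\it Estimate \eqref{inter}.}
For $k=0$ the left side equals $|\int(\bar v\nabla u-u\nabla\bar v)\cdot\nabla\chi_1\,dx|$. This is $\lesssim\|u\|_*\|v\|_*$, since $\zeta=1$ near the support of $\nabla\chi_1$.

For $k=1$ let $w=\Lambda_1u$ and $w'=\Lambda_2v$. Both $(\Theta+i\beta)w$ and $(\Theta-i\beta)w'$ vanish at $r=0$. So no boundary term appears when we apply \eqref{loc-id} to the forms $\fh_D$ and $\fh_\fb$:
\begin{align*}
\fh_D(\cT_1u,v)&=\fa((\Theta+i\beta)w,w')+\langle(\Theta+i\beta)w,E_2v\rangle,\\
\fh_\fb(u,\cT_1^*v)&=\fa(w,(\Theta-i\beta)w')+\langle E_1u,(\Theta-i\beta)w'\rangle .
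\end{align*}
On subtracting, the two terms $i\beta\,\fa(w,w')$ cancel, and \eqref{err} gives
\[
\fh_D(\cT_1u,v)-\fh_\fb(u,\cT_1^*v)=-i\,\fc(w,w')+O(\|u\|_*\|v\|_*).
\]
The form $\fc$ is nonnegative on all of $H^1(M)$. Hence $|\fc(w,w')|\le\fc(w)^{1/2}\fc(w')^{1/2}$, which proves \eqref{inter}. \hfill$\square$

\section{Homogeneous estimates (Proof of Theorem \ref{trans})}

For a function $z$ on $[0,1]$ with values in a Hilbert space $X$, and for $1\le\varrho<\infty$, let
\[
\|z\|_{V^\varrho}=\|z(0)\|_X+\sup\Big(\sum_l\|z(t_l)-z(t_{l-1})\|_X^\varrho\Big)^{1/\varrho},
\]
where the supremum is over finite increasing sequences. A $V^2$ bound implies an $H^b$ bound in time for every $b<1/2$. Thus \eqref{V2} below is our counterpart of the $X^{0,b}$ estimate of \cite{HY}.

\begin{proposition}\label{smooth}
Let $u_0\in\Dom H_\fb$ and $u(t)=U_\fb(t)u_0$. For every interval $I$ of length at most $3$,
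\begin{equation}\label{kato}
\int_I\fn(u(t))^2dt\lesssim\|u_0\|_{L^2}^2 .
\end{equation}
Moreover, for $k=0,1$,
\begin{equation}\label{V2}
\|U_D(-t)\cT_ku(t)\|_{V^2}\lesssim\|u_0\|_{L^2}.
\end{equation}
\end{proposition}

We also need the following lemma from \cite{KT,HHK}, whose short proof we include.

\begin{lemma}\label{var}
Let $W(t):X\to L^2(\Omega)$, $0\le t\le1$, be strongly continuous linear maps with $\|W(t)f\|_{L^q_1L^p}\lesssim\|f\|_X$, where $q<\infty$. If $z$ is continuous and $\varrho<q$, then $\|W(t)z(t)\|_{L^q_1L^p}\lesssim\|z\|_{V^\varrho}$.
\end{lemma}

We prove Proposition \ref{smooth} and Lemma \ref{var} after showing how they are used.

\medskip\noindent{\bf Proof of Theorem \ref{trans}.}
The case $q=\infty$ is conservation of mass, so let $2<q<\infty$. By density we may take $u_0\in\Dom H_\fb$. Apply Lemma \ref{var} with $W=U_D$, $\varrho=2$ and $z(t)=U_D(-t)\cT_ku(t)$. By \eqref{V2} we get $\|\cT_ku\|_{L^q_1L^p}\lesssim\|u_0\|_{L^2}$ for $k=0,1$. Then \eqref{recover} gives \eqref{str}. \hfill$\square$

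\medskip\noindent{\bf Proof of Proposition \ref{smooth}.}

\smallskip\noindent\underline{\it Smoothing away from the obstacle.}
We first show that
\begin{equation}\label{doi}
\int_I\|u(t)\|_*^2dt\lesssim\|u_0\|_{L^2}^2 .
\end{equation}
We use Doi's argument \cite{Do} with a multiplier that vanishes near $K$. Let $f(x)$ be radial, with $f=0$ for $|x|\le R_0$ and with radial derivative $e^{-1/(|x|-R_0)}$ for $|x|>R_0$. Then $f$ is convex, its Hessian is positive definite for $|x|>R_0$, and $\nabla f$ is bounded together with all its derivatives. So the symbol $a=\nabla f\cdot\xi/\langle\xi\rangle$ has order $0$, and for some $c>0$,
\[
2\xi\cdot\nabla_xa=2\nabla^2f(\xi,\xi)/\langle\xi\rangle\ge c\,\zeta^2\langle\xi\rangle-C .
\]
Let $\mathcal A=\psi_0\,a^w\psi_0$, where $a^w$ is the Weyl quantization and $\psi_0$ is a real smooth function equal to $0$ near $K$ and to $1$ near $\{|x|\ge R_0\}$. On the support of $\psi_0$, the function $u(t)$ belongs to $H^2$ and solves the free equation. The sharp G{\aa}rding inequality therefore gives
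\[
\frac d{dt}\langle\mathcal Au,u\rangle=\langle i[-\Delta,\mathcal A]u,u\rangle\ge c\|\zeta u\|_{H^{1/2}}^2-C\|u\|_{L^2}^2 .
\]
Since $\mathcal A$ is bounded on $L^2$, integration in time gives \eqref{doi}.

\smallskip\noindent\underline{\it Estimate \eqref{kato}.}
By \eqref{map},
\[
\frac d{dt}\langle\cP_ju,u\rangle=2\im\langle H_\fb u,\cP_ju\rangle=2\im\fh_\fb(u,\cP_ju).
\]
We integrate \eqref{mono} over $I$, and use \eqref{doi} and the $L^2$ boundedness of $\cP_j$. This gives \eqref{kato}.

\smallskip\noindent\underline{\it Estimate \eqref{V2}.}
Let $z(t)=U_D(-t)\cT_ku(t)$. For $v_0\in\Dom H_D$ let $v(t)=U_D(t)v_0$. By \eqref{map},
\[
\frac d{dt}\langle z(t),v_0\rangle=\frac d{dt}\langle\cT_ku,v\rangle=i\big[\fh_D(\cT_ku,v)-\fh_\fb(u,\cT_k^*v)\big].
\]
Apply \eqref{inter}, the Cauchy--Schwarz inequality in time, and \eqref{kato} for the Dirichlet solution $v$. Taking the supremum over $\|v_0\|_{L^2}\le1$, we obtain
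\[
\|z(t_l)-z(t_{l-1})\|_{L^2}^2\lesssim\int_{t_{l-1}}^{t_l}\fn(u(t))^2dt .
\]
Summing in $l$ and using \eqref{kato} for $u$ gives \eqref{V2}. \hfill$\square$

\medskip\noindent{\bf Proof of Lemma \ref{var}.}
Assume $\|z\|_{V^\varrho}=1$. For $m\ge0$ let $z_m$ be the step function that starts at $z(0)$ and is reset to $z(t)$ whenever its distance from $z(t)$ reaches $2^{-m}$. It has at most $2^{m\varrho}$ jumps, and $z_m\to z$ uniformly. The function $z_{m+1}-z_m$ has $O(2^{m\varrho})$ steps, each of norm at most $2^{1-m}$. Applying the hypothesis on each step gives
\[
\|W(t)(z_{m+1}-z_m)(t)\|_{L^q_1L^p}\lesssim2^{-m}\,2^{m\varrho/q}.
\]
This is summable since $\varrho<q$, and $z_0$ is estimated in the same way. \hfill$\square$

\section{The boundary trace estimate}

From now on $K$ is strictly convex. Let $\psi\in C_c^\infty(-1,2)$ be equal to $1$ on $[0,1]$.

\begin{proposition}\label{trace}
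For $u_0\in\Dom H_\fb$ we have $\|\psi(t)\,\gamma U_\fb(t)u_0\|_\cB\lesssim\|u_0\|_{L^2}$.
\end{proposition}

We shall use that $e^{\mp\vartheta A}$ rotates the variable $r$. Suppose $f$ is holomorphic in $\re z>0$, and is bounded and decays exponentially in each smaller sector. Then $s\mapsto D_sf$ extends holomorphically to $|\im s|<\pi/2$. So $f$ lies in the domain of $e^{\mp\vartheta A}$, and
\begin{equation}\label{rot}
e^{\mp\vartheta A}f(r)=e^{\pm i\vartheta/2}f(e^{\pm i\vartheta}r).
\end{equation}

\noindent{\bf Proof of Proposition \ref{trace}.}
Assume $\|u_0\|_{L^2}=1$. Let $u=U_\fb(t)u_0$, $w=\psi\Lambda_1u$ and $d_0(r)=r(1+r)^{-3}$. Strict convexity gives $d(rQ)\gtrsim d_0(r)$. So, by \eqref{pos} and \eqref{kato},
\begin{equation}\label{X}
\int_\R\Big(\|\partial_rw^\flat\|^2+\|d_0^{1/2}\nabla_\Gamma w^\flat\|^2+\|w^\flat\|^2\Big)dt\lesssim1 .
\end{equation}

We test $w$ against boundary layers. Let $\eta(r)=re^{-r}$ and $\tilde\eta=\cosh(\vartheta A)\eta$. By \eqref{rot}, $\tilde\eta$ is real, $|\tilde\eta(r)|\le re^{-r/2}$, and $\int_0^\infty\tilde\eta\,dr=\cos(\vartheta/2)$. With $\kappa=\kappa_j(\tau)$, define
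\[
m_j(\tau)=\int_0^\infty\widehat w_j(r,\tau)\,\eta(\kappa r)\,dr=\int_0^\infty\widehat w^\flat_j(r,\tau)\,\tilde\eta(\kappa r)\,dr .
\]
The two integrals agree because $w=\cosh(\vartheta A)w^\flat$, and $\cosh(\vartheta A)$ is self-adjoint and commutes with dilations. Integrating by parts and using \eqref{traces}, we get
\[
\kappa\,m_j(\tau)=\widehat w_j(0,\tau)+\int_0^\infty\partial_r\widehat w_j^\flat(r,\tau)\Big(\int_{\kappa r}^\infty\tilde\eta\Big)dr .
\]
Hence $\kappa|\widehat w_j(0,\tau)|^2\lesssim\kappa^3|m_j(\tau)|^2+\|\partial_r\widehat w^\flat_j(\cdot,\tau)\|^2$. Since $w(0)=\psi\gamma u$, by \eqref{X} it suffices to show that
\begin{equation}\label{m}
\sum_j\int\kappa^3|m_j(\tau)|^2d\tau\lesssim1 .
\end{equation}
We consider two regions.

\smallskip\noindent$\bullet$ Region 1: $|\tau+\mu_j^2|\le1+\mu_j^{4/3}$.\qquad$\bullet$ Region 2: $|\tau+\mu_j^2|>1+\mu_j^{4/3}$.

\smallskip\noindent\underline{\it Region 1.}
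Here $\kappa^3\lesssim1+\mu_j^2$. Since $\kappa\ge1$, we have $\int d_0^{-1}|\tilde\eta(\kappa r)|^2dr\lesssim1$. So the Cauchy--Schwarz inequality gives
\[
\kappa^3|m_j|^2\lesssim\int_0^\infty(1+\mu_j^2d_0)\,|\widehat w_j^\flat|^2dr .
\]
By Plancherel's theorem and \eqref{X}, this region contributes $O(1)$ to \eqref{m}.

\smallskip\noindent\underline{\it Region 2.}
Here $\kappa^2\simeq|\tau+\mu_j^2|$, and we use the equation. Let $a_j(\tau)$ be bounded and compactly supported, and nonzero for only finitely many $j$. Put
\[
\varphi=\frac1{2\pi}\sum_je_j(y)\int e^{it\tau}a_j(\tau)\,\eta(\kappa r)\,d\tau,\qquad N^2=\sum_j\int\kappa|a_j|^2d\tau .
\]
Since $\varphi$ vanishes at $r=0$, identity \eqref{loc-id} gives
\[
i\langle w_t,\varphi\rangle=\fa(w,\varphi)+\langle F_1,\varphi\rangle,\qquad F_1=\psi E_1u+i\psi'\Lambda_1u .
\]
We subtract $\langle\nabla_\Gamma w,\nabla_\Gamma\varphi\rangle$ from both sides and integrate in time. This yields
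\begin{equation}\label{test}
-\frac1{2\pi}\sum_j\int(\tau+\mu_j^2)\,m_j\bar a_j\,d\tau=I_1+I_2+I_3,
\end{equation}
where
\[
I_1=\int\langle w_r,\varphi_r\rangle dt,\qquad I_2=\int\langle\nabla_\Gamma w,(G-1)\nabla_\Gamma\varphi\rangle dt,\qquad I_3=\int\langle F_1,\varphi\rangle dt .
\]
We claim that each of these is $O(N)$.

By \eqref{mel}, $\langle w_r,\varphi_r\rangle=\langle\partial_rw^\flat,\cosh(\vartheta(A+i))\varphi_r\rangle$. By \eqref{rot} and Plancherel's theorem,
\[
\int\|e^{\mp\vartheta A}\varphi_r\|^2dt\simeq\sum_j\int|a_j|^2\kappa^2\int_0^\infty|\eta'(e^{\pm i\vartheta}\kappa r)|^2dr\,d\tau\simeq N^2 .
\]
So $|I_1|\lesssim N$ by \eqref{X}.

In $I_2$ we write $\nabla_\Gamma w=\cosh(\vartheta A)\nabla_\Gamma w^\flat$ and move $\cosh(\vartheta A)$ to the second factor. Since $|G(e^{\pm i\vartheta}r)-1|\lesssim r$, from \eqref{rot} and \eqref{X} we obtain
\[
|I_2|^2\lesssim\sum_\pm\sum_j\int|a_j|^2\mu_j^2\int_0^\infty\frac{r^2}{d_0(r)}|\eta(e^{\pm i\vartheta}\kappa r)|^2dr\,d\tau
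\lesssim\sum_j\int\frac{\mu_j^2}{\kappa^2}|a_j|^2d\tau\le N^2 .
\]
The last step is the inequality $\mu_j^2\le\kappa^3$. It is the reason for the term $\mu_j^{4/3}$ in \eqref{kappa}.

In $I_3$ we move the derivative in $E_1u$ onto $\varphi$. This gives $|I_3|^2\lesssim\int(\|\varphi\|^2+\|\varphi_r\|^2)dt\lesssim N^2$.

Thus \eqref{test} is $O(N)$ for all such $a_j$. By duality,
\[
\sum_j\int(\tau+\mu_j^2)^2\kappa^{-1}|m_j|^2d\tau\lesssim1 ,
\]
which gives \eqref{m} in Region 2. \hfill$\square$

\section{Proof of the forced linear ibvp estimates (Theorem \ref{lin})}

We split \eqref{sol} into the three problems with data $u_0$, $F$ and $g$. The last one requires the following property of $\cB'$.

\begin{lemma}\label{cut}
If $I_l$ are finitely many disjoint intervals and $g\in L^2(\Gamma\times\R)$, then
\[
\sum_l\|1_{I_l}(t)g\|_{\cB'}^2\lesssim\|g\|_{\cB'}^2 .
\]
\end{lemma}

\noindent{\bf Proof of Lemma \ref{cut}.}
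By duality it suffices to show that $\|\sum_l1_{I_l}f_l\|_\cB^2\lesssim\sum_l\|f_l\|_\cB^2$. By \eqref{B-split}, this follows from the same inequality for the $L^2(\R)$ norm, where it is clear, and for the scalar seminorm
\[
\|f\|_{\dot H^{1/4}}^2\simeq\iint\frac{|f(t)-f(t')|^2}{|t-t'|^{3/2}}\,dt\,dt' .
\]
Let $f=\sum_l1_{I_l}f_l$. Pairs $(t,t')$ lying in the same interval contribute at most $C\sum_l\|f_l\|_{\dot H^{1/4}}^2$. For the other pairs we use $|f(t)-f(t')|^2\le2|f(t)|^2+2|f(t')|^2$. They contribute at most
\[
C\sum_l\int_{I_l}|f_l(t)|^2\operatorname{dist}(t,\partial I_l)^{-1/2}dt\lesssim\sum_l\|f_l\|_{\dot H^{1/4}}^2 ,
\]
by Hardy's inequality $\int|h(t)|^2|t-t_0|^{-1/2}dt\lesssim\|h\|_{\dot H^{1/4}}^2$. \hfill$\square$

\medskip\noindent{\bf Proof of Theorem \ref{lin}.}
By \cite[Theorem 1.7]{Iv}, estimate \eqref{str} holds for the Dirichlet condition and all admissible pairs when $K$ is strictly convex. By Theorem \ref{trans} it holds for $\fb$. This handles $S[u_0,0;0]$.

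By density we may assume that $F$ and $g$ are square integrable. The remaining terms of \eqref{sol} are $-iU_\fb(t)z_F(t)$ and $-iU_\fb(t)z_g(t)$, where
\[
z_F(t)=\int_0^tU_\fb(-t')F(t')\,dt',\qquad z_g(t)=\int_0^tU_\fb(-t')\gamma^*g(t')\,dt' .
\]
Let $I=(t_1,t_2)\subset[0,1]$. The dual form of \eqref{str} gives
\[
\|z_F(t_2)-z_F(t_1)\|_{L^2}\lesssim\|F\|_{L^{\tilde q'}(I;L^{\tilde p'})}.
\]
Since $\tilde q'<2$, it follows that $z_F$ is continuous and $\|z_F\|_{V^2}\lesssim\|F\|_{L_1^{\tilde q'}L^{\tilde p'}}$.

Next, for $v_0\in\Dom H_\fb$, Proposition \ref{trace} gives
\[
|\langle z_g(t_2)-z_g(t_1),v_0\rangle|=\Big|\int\big\langle1_Ig,\psi\gamma U_\fb(t)v_0\big\rangle dt\Big|\lesssim\|1_Ig\|_{\cB'}\|v_0\|_{L^2}.
\]
So $z_g$ takes values in $L^2(\Omega)$. It is continuous, because $\|1_Ig\|_{\cB'}\lesssim\|1_Ig\|_{L^2}$. By Lemma \ref{cut}, $\|z_g\|_{V^2}\lesssim\|g\|_{\cB'}$.

These bounds give \eqref{lin-est} for $q=\infty$. For $2<q<\infty$ we apply Lemma \ref{var} with $W=U_\fb$ and $\varrho=2$. \hfill$\square$

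\section{Optimality of the boundary space (Proof of Theorem \ref{opt})}

Let $u=S[0,g;0]$. Theorem \ref{lin} and the embedding $L^{4/3}(\R;L^2(\Gamma))\subset\cB'$ give
\[
\|u\|_{L^\infty_1L^2}\lesssim\|g\|_{\cB'}\lesssim\kappa^{-3/2}.
\]
It remains to bound $u$ from below. Take $a\in C_c^\infty([0,1))$ equal to $1$ near $0$, and let $\Phi=g(y,t)\,a(\kappa r)$. This function satisfies the Neumann condition and is supported in $0<t<\kappa^{-2}\le1$. The weak form of the equation for $u$ gives
\begin{equation}\label{weak}
\int_0^1\langle u,(i\partial_t+\Delta)\Phi\rangle dt=\int_0^1\langle g,\gamma\Phi\rangle dt\simeq\kappa^{-2}.
\end{equation}

By \eqref{coord}, for $r\le1$ we have
\[
\Delta=\partial_r^2+O(1)\partial_r+\Delta_\Gamma+rL,
\]
where $L$ is a second order tangential operator with bounded coefficients. Also, $|\tau_0+\mu_j^2|\le\kappa^2$ and $\|e_j\|_{H^2(\Gamma)}\lesssim1+\mu_j^2\lesssim\kappa^3$, while $r\le\kappa^{-1}$ on the support of $\Phi$. Hence $\|(i\partial_t+\Delta)\Phi(t)\|_{L^2}\lesssim\kappa^2\kappa^{-1/2}$, and so
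\[
\|(i\partial_t+\Delta)\Phi\|_{L^1_1L^2}\lesssim\kappa^{-1/2}.
\]
Now \eqref{weak} gives $\|u\|_{L^\infty_1L^2}\gtrsim\kappa^{-3/2}$. \hfill$\square$

\section{Proof of well-posedness (Theorem \ref{wp})}

With Theorem \ref{lin} in hand, the argument is that of the whole space \cite{CW}. The pair $(q,p)$ is admissible. Write $\|\cdot\|$ for the norm of $L^q_TL^p$, and let $\theta=1-n\sigma/4\ge0$. H\"older's inequality gives
\[
\big\||u|^\sigma u-|v|^\sigma v\big\|_{L^{q'}_TL^{p'}}\lesssim T^\theta\big(\|u\|^\sigma+\|v\|^\sigma\big)\|u-v\| .
\]
Let $\Psi(u)=S[u_0,g;\mp|u|^\sigma u]$ and $\delta=\|S[u_0,g;0]\|$. By \eqref{lin-est},
\begin{gather*}
\|\Psi(u)\|\le\delta+CT^\theta\|u\|^{\sigma+1},\\
\|\Psi(u)-\Psi(v)\|\le CT^\theta\big(\|u\|^\sigma+\|v\|^\sigma\big)\|u-v\| .
\end{gather*}
Thus $\Psi$ is a contraction on the ball of radius $2\delta$ as soon as $T^\theta\delta^\sigma$ is below a fixed small constant.

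We have $\delta\lesssim\|u_0\|_{L^2}+\|g\|_{\cB'}$. This gives the lifespan \eqref{life} when $\theta>0$, and $T=1$ for small data when $\theta=0$. For large data and $\theta=0$, we use that $\delta\to0$ as $T\to0$. By \eqref{lin-est}, the same $T$ then works for all nearby data.

The fixed point belongs to $C([0,T];L^2)$ by Theorem \ref{lin}. Lipschitz dependence follows by applying the difference estimate to two solutions. So does uniqueness, after dividing $[0,T]$ into intervals on which both solutions have small norm.

Finally, suppose $g=0$. The function $u=S[u_0,0;F]$ satisfies
\[
\|u(t)\|_{L^2}^2=\|u_0\|_{L^2}^2+2\im\int_0^t\langle F,u\rangle dt'
\]
for $F\in L^1_TL^2$. By \eqref{lin-est} and density, this also holds for $F\in L^{q'}_TL^{p'}$. Taking $F=\mp|u|^\sigma u$ shows that the mass is conserved. For $\sigma<4/n$ we can therefore iterate with the fixed time step \eqref{life}. \hfill$\square$

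\section{The wave equation (Proof of Theorem \ref{wave})}

Let $\mathcal E^s_\fb=\mathcal H^s_\fb\times\mathcal H^{s-1}_\fb$, and let $\mathcal W_\fb(t)$ be the wave group. It is bounded on $\mathcal E^s_\fb$ for $|t|\le1$. For the Dirichlet condition, \eqref{wave-est} is the theorem of Smith and Sogge \cite{SS}.

Note that $\mathcal H^1_\fb=\cV_\fb$. By \eqref{map}, duality and interpolation, $\cP_j$ is bounded on $\mathcal H^{1/2}_\fb$, and $\cT_k:\mathcal E^s_\fb\to\mathcal E^s_D$ is bounded for $0\le s\le1$. Interpolation also gives $\|u\|_*\lesssim\|u\|_{\mathcal H^{1/2}_\fb}$.

Let $u$ be a solution with data $\mathbf u_0\in(\Dom H_\fb)^2$. Then
\[
\frac d{dt}\im\langle u_t,\cP_ju\rangle=-\im\fh_\fb(u,\cP_ju).
\]
Integrating \eqref{mono} in time therefore gives
\begin{equation}\label{kato-w}
\int_0^1\fn(u(t))^2dt\lesssim\|\mathbf u_0\|^2_{\mathcal E^{1/2}_\fb}.
\end{equation}
If $v$ is a Dirichlet solution of the same regularity, then
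\[
\frac d{dt}\big[\langle\cT_ku_t,v\rangle-\langle\cT_ku,v_t\rangle\big]=\fh_D(\cT_ku,v)-\fh_\fb(u,\cT_k^*v).
\]
The pairing in brackets is invariant under $\mathcal W_D$ and identifies $\mathcal E^{1/2}_D$ with its dual. Set $z(t)=\mathcal W_D(-t)\cT_k\mathcal W_\fb(t)\mathbf u_0$. As in the proof of \eqref{V2}, estimates \eqref{inter} and \eqref{kato-w} show that the $V^2$ norm of $z$ in $\mathcal E^{1/2}_D$ is $\lesssim\|\mathbf u_0\|_{\mathcal E^{1/2}_\fb}$.

Now fix a partition of $[0,1]$, and consider the linear map sending $\mathbf u_0$ to the sequence of increments of $z$. It is bounded from $\mathcal E^{1/2}_\fb$ to $\ell^2(\mathcal E^{1/2}_D)$. It is also bounded from $\mathcal E^s_\fb$ to $\ell^\infty(\mathcal E^s_D)$ for $s=0$ and $s=1$. These bounds do not depend on the partition. By complex interpolation, for $0<s<1$,
\[
\|z\|_{V^\varrho}\lesssim\|\mathbf u_0\|_{\mathcal E^s_\fb}\quad\text{with }X=\mathcal E^s_D,\qquad\frac1\varrho=\min\{s,1-s\}.
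\]

For the exponents of Theorem \ref{wave} we have $1/q<s$ and $1/q+s=n(\frac12-\frac1p)<1$. Thus $\varrho<q$. We apply Lemma \ref{var} with $W(t)$ equal to the first component of $\mathcal W_D(t)$, and obtain $\|\cT_ku\|_{L^q_1L^p}\lesssim\|\mathbf u_0\|_{\mathcal E^s_\fb}$ for $k=0,1$. Estimate \eqref{recover} and density give \eqref{wave-est}. \hfill$\square$

\end{document}
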